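# List colouring two matroids: a gap for every $k$, and asymptotic equality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garami constructed two matroids with common chromatic number $2$ and common list chromatic number $3$. We extend this separation to every chromatic number $k\ge2$, and we determine the largest possible list chromatic number asymptotically. The intersection of two $k$-colourable matroids is always list colourable with $k+O(k^{5/6})$ colours, whatever the size of the ground set. The best previous general bound was $2k$. In particular, the Aharoni–Berger colouring conjecture holds asymptotically, even for lists.

## 1. Introduction

Let $M_1,M_2$ be loopless matroids on a finite set $E$. A *colouring* of $(M_1,M_2)$ assigns colours to the elements so that every colour class is independent in both matroids. An *$L$-colouring* must also give each $e$ a colour from a prescribed list $L(e)$. Let $\chi(M_1,M_2)$ be the least number of colours in a colouring. Let $\chi_\ell(M_1,M_2)$ be the least list size that guarantees an $L$-colouring. A single matroid $M$ is *$k$-colourable*, written $\chi(M)\le k$, if its ground set is a union of $k$ independent sets. Put
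$$F(k)=\max\{\chi_\ell(M_1,M_2):\ \chi(M_1,M_2)=k\}.$$

### Previous results

Király asked whether $F(k)=k$, and Aharoni, Berger, Guo and Kotlar [2] stated this as a conjecture. The equality $\chi_\ell=\chi$ holds for two partition matroids (Galvin [11], Guo [13]). Garami [12] disproved the conjecture with a graphic matroid and a partition matroid on 18 elements, showing that $F(2)\ge3$. He asked how large the gap can be.

The best general upper bound was $F(k)\le 2k$ [2], refined by Berger and Guo [7] to
$$\chi_\ell(M_1,M_2)\le\chi(M_1)+\chi(M_2). \tag{1}$$
For a graphic matroid and a partition matroid, the work of Bérczi, Schwarcz and Yamaguchi [6] gives $2k-1$. Whether this can be improved for $k\ge3$ was left open in [12].

The factor $2$ was also the barrier for ordinary colouring. For two $k$-colourable matroids, Aharoni and Berger proved $\chi(M_1,M_2)\le2k$ and conjectured $\chi(M_1,M_2)\le k+1$; see [1, 3]. Montgomery and Sauermann [16] obtained $(1+o(1))k$ in the setting of Rota's basis conjecture. Arndt, Moseley, Pruhs, Swamy and Zlatin [4] proved the bound $k+O(k^{4/5}\log^{1/5}|E|)$, which is $(1+o(1))k$ when $\log|E|=o(k)$.

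### New results

**Theorem 1.** For every $k\ge2$ there are a graphic matroid $M_1$ and a unit-capacity partition matroid $M_2$, on $k^2(3k-1)/2$ elements, with
$$\chi(M_1,M_2)=k\qquad\text{and}\qquad \chi_\ell(M_1,M_2)=k+1.$$
The uncolourable lists of size $k$ use only $k+1$ colours in total.

The case $k=2$ is the main theorem of [12], with 10 elements instead of 18. Our main result is an asymptotically matching upper bound.

**Theorem 2.** There is an absolute constant $k_0$ such that, for $k\ge k_0$, any two $k$-colourable matroids on the same ground set satisfy
$$\chi_\ell(M_1,M_2)\le k+35k^{5/6}.$$

Thus
$$k+1\le F(k)\le k+O(k^{5/6})\qquad(k\ge2).$$
So Király's equality fails for every $k\ge 2$ but holds asymptotically. We do not decide whether $F(k)-k$ is bounded, which is Question 3.1 of [12].

The main step towards Theorem 2 is the following.

**Theorem 3.** Let $t\ge17$ be an integer, let $M_1,M_2$ be $k$-colourable, and let every list $L(e)$ have size at least $(1+8/t)k$. Then there is a set $U\subseteq E$ such that $E\setminus U$ has an $L$-colouring and $\chi(M_i|U)\le73t^4$ for $i=1,2$.

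Take identical lists and $t=\max\{17,\lceil k^{1/5}\rceil\}$, and colour $U$ with $146t^4$ new colours using (1). This removes the dependence on $|E|$ from the bound of [4]. Unlike [4], we make no algorithmic claim.

**Corollary 4.** Any two $k$-colourable matroids satisfy $\chi(M_1,M_2)\le k+O(k^{4/5})$.

### Method

To prove Theorem 3, we take a partial colouring and move each colour class fractionally towards the uncoloured set. This makes the uncoloured set fractionally sparser. We then round all colours simultaneously, with an error that depends on neither $|E|$ nor the number of colours.

The rounding uses dimension counting as in Beck and Fiala [5], and the iterative refinement of Linhares, Olver, Swamy and Zenklusen [14]. It needs two further ingredients:

- A relaxation of matroid intersection in which every point can move in many directions (Section 4). This builds on the idea of cutting long alternating paths at a small loss, as in [8].
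- A second-order argument that limits the waste from covering an element with several colours (Section 5).

To finish the colouring we use reserved colours, as in list edge colouring [15]. They are chosen along a chain of minors reminiscent of [10]. The use of $K_4$ gadgets in Theorem 1 follows [12].

## 2. Preliminaries

Write $x(A)=\sum_{e\in A}x_e$ and $[k]=\{1,\dots,k\}$. For a matroid $M$ on $E$ with rank function $r_M$, let
$$P(M)=\{x\in\mathbb R_{\ge0}^E:\ x(A)\le r_M(A)\text{ for all }A\subseteq E\}.$$
It suffices to impose the rank inequalities for flats. A set $A$ is *tight* for $x$ if $x(A)=r_M(A)$. A coordinate is *fractional* if it lies in $(0,1)$.

A set $U$ is *$\rho$-sparse* in $M$ if $|A|\le\rho\, r_M(A)$ for all $A\subseteq U$, or equivalently if $\mathbf 1_U\in\rho P(M)$. For a positive integer $\rho$, Edmonds' theorem [9] says that this is equivalent to $\chi(M|U)\le\rho$.

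A *reduction* of $M$ is a matroid on the same ground set whose independent sets are all independent in $M$. A set that is $\rho$-sparse in a reduction is $\rho$-sparse in $M$. We use the following standard facts, which follow from the formula $r_{M/A}(B)=r_M(A\cup B)-r_M(A)$.

**Refinement.** The matroid $(M|A)\oplus(M/A)$ is a reduction of $M$. If $A$ is tight for $x\in P(M)$, then $x$ lies in the polytope of this reduction. If $M$ is loopless and $A$ is a flat, both summands are loopless.

Besides Edmonds' theorem, (1) and Chernoff's bound, we use Galvin's theorem [11] in this form: two unit-capacity partition matroids whose classes have size at most $d$ satisfy $\chi_\ell\le d$.

## 3. Proof of Theorem 1

**The gadget.** Take four vertices $v_0,v_1,v_2,v_3$. For $i=1,2,3$, join $v_0$ to $v_i$ by a bundle $B_i$ of $k-1$ parallel edges. Add the edges $e_1=v_2v_3$, $e_2=v_1v_3$ and $e_3=v_1v_2$.

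Call a colouring of these $3k$ edges from $[k]$ *valid* if every colour class is a forest and the edges of $B_3\cup\{e_3\}$ have distinct colours. In a valid colouring every class is a spanning tree, and each $B_i$ misses exactly one colour $m_i$.

**Claim.** In a valid colouring, $e_1$ has colour $m_2$, $e_2$ has colour $m_1$, and $m_1\ne m_2$. Conversely, every pair $m_1\ne m_2$ occurs in some valid colouring.

*Proof.* The edge $e_3$ has colour $m_3$. The tree of colour $m_3$ covers $v_0$ and has no triangle, so it meets exactly one of $B_1,B_2$. By symmetry, assume $m_3=m_1\ne m_2$.

The tree of colour $m_2$ meets $B_1$ and $B_3$, and avoids $B_2$ and $e_3$. It cannot contain $e_2$, which would close a triangle, so it contains $e_1$. The tree of colour $m_1$ therefore consists of an edge of $B_2$, the edge $e_3$ and the edge $e_2$.

Conversely, given $m_1\ne m_2$, use these two trees, and make every other colour class a star at $v_0$. ∎

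**The construction.** Call $(e_1,B_2)$ and $(e_2,B_1)$ the two *lanes* of the gadget. In a valid colouring, the single edge of a lane has the colour missing from its bundle, and the single edges of the two lanes have different colours.

For every pair $\{p,q\}\subseteq[k]$, take a disjoint copy of the gadget. Assign one of its lanes to $p$ and the other to $q$. List the lanes assigned to $p$ as $(a^p_j,A^p_j)$ for $1\le j\le k-1$. For each $p$, add one more component consisting of $k$ parallel edges, split into an edge $a_0^p$ and a bundle $A_0^p$.

Let $M_1$ be the cycle matroid of the resulting graph. It has $3k\binom k2+k^2=k^2(3k-1)/2$ elements. The classes of $M_2$ are the sets $B_3\cup\{e_3\}$ of the gadgets, together with the sets
$$A_j^p\cup\{a_{j+1}^p\}\qquad(p\in[k],\ j\in\mathbb Z/k\mathbb Z).$$

**The chromatic number is $k$.** Give every $a_j^p$ colour $p$, and colour every $A_j^p$ bijectively with $[k]\setminus\{p\}$. By the Claim, this extends to a colouring of $(M_1,M_2)$. The classes of $M_2$ have size $k$, so fewer colours do not suffice.

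**Lists of size $k$ do not suffice.** Give all gadget edges the list $[k]$. Give each $a_0^p$ the list $\{0,\dots,k\}\setminus\{1\}$, and each edge of $A_0^p$ the list $\{0,\dots,k\}\setminus\{2\}$.

Suppose that there is an $L$-colouring. By the Claim and the classes of $M_2$, the edges $a_1^p,\dots,a_{k-1}^p$ have a common colour $\gamma_p\in[k]$. Again by the Claim, $\gamma_1,\dots,\gamma_k$ are distinct. Hence $\gamma_p=1$ for some $p$.

Then $A_{k-1}^p$ uses the colours $2,\dots,k$, which forces $a_0^p$ to have colour $0$. The parallel bundle $A_0^p$ must use all $k-1$ nonzero colours in its list, including $1$. But $a_1^p$ also has colour $1$, and $A_0^p\cup\{a_1^p\}$ is a class of $M_2$. This is a contradiction.

**Lists of size $k+1$ suffice.** Partition each gadget into $B_1$, $B_2\cup\{e_3\}$ and $B_3\cup\{e_1,e_2\}$. This groups its edges by their endpoint of larger index. Make each remaining component a single class.

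Every cycle has two edges in one class, so these classes define a partition matroid that is a reduction of $M_1$. They have size at most $k+1$. Galvin's theorem gives $\chi_\ell(M_1,M_2)\le k+1$. ∎

## 4. A flexible relaxation of matroid intersection

Call a compact set $X\subseteq[0,1]^S$ *$D$-flexible* if the following holds. For every $x\in X$ with $f$ fractional coordinates, there is a linear subspace $W\subseteq\mathbb R^S$ of dimension at least $f/D$ such that $x+w\in X$ for all sufficiently short $w\in W$. The vectors of $W$ necessarily vanish on the integral coordinates of $x$. The set $X$ need not be convex.

Matroid intersection polytopes are not $D$-flexible for any fixed $D$: the all-$\frac12$ fractional matching of a long even cycle has only one degree of freedom. The next lemma shows that a small loss removes this obstacle.

**Lemma 5.** Let $N_1,N_2$ be matroids on $S$, and let $t\ge2$ be an integer. There is an $18t$-flexible set $X\subseteq[0,1]^S$ such that:

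1. every integral point of $X$ is the indicator vector of a common independent set;
2. for every $y\in P(N_1)\cap P(N_2)$, the set $X$ contains the vector with coordinates $y_s-\frac1t\min\{y_s,1-y_s\}$.

*Proof.* **Step 1: definition of $X$.** A *string* is a sequence $(s_1,\dots,s_{2t-1})$ of distinct elements of $S$. Its *links* are the pairs $\{s_j,s_{j+1}\}$, which are given types 1 and 2 alternately, starting with either type. A *frame* consists of the following data.

- A family of disjoint strings. Let $S_i$ be the set of elements of $S$ that lie in no link of type $i$.
- For $i=1,2$, a matroid $K_i$ on $S_i$. We require that the direct sum of $K_i$ with one copy of the uniform matroid $U_{1,2}$ on each link of type $i$ is a reduction of $N_i$.
- A set $H\subseteq S$ containing no element in an odd position of a string.

An element in no string is *loose*. The *pieces* are the strings and the one-element sets formed by loose elements. The *terminals* are the loose elements and the ends of strings. A loose element belongs to both $S_1$ and $S_2$, an end of a string belongs to exactly one, and all other elements belong to neither.

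Call $y\in[0,1]^S$ *admissible* for the frame if $y|_{S_i}\in P(K_i)$ for $i=1,2$, if $y_s\ge\frac12$ for $s\in H$, and if on each string, with $a=y_{s_1}$ and $b=y_{s_{2t-1}}$,
$$
y_{s_{2j-1}}=\frac{(t-j)a+(j-1)b}{t-1}\quad(1\le j\le t),\qquad
y_{s_{2j}}=1-\frac{(t-j)a+jb}{t}\quad(1\le j<t). \tag{2}
$$
For admissible $y$, put
$$
\hat y_s=\begin{cases}y_s-(1-y_s)/t,&s\in H,\\ y_s-y_s/t,&s\notin H.\end{cases}
$$
Then $0\le\hat y\le y$, and $\hat y_s$ is fractional whenever $y_s$ is. For a piece $T$, let
$$
R_T(y)=\{z\in[0,1]^T:\ z_s\le y_s\text{ for terminals }s,\quad z_s+z_{s'}\le1\text{ for links }\{s,s'\}\}.
$$
We have $\hat y|_T\in R_T(y)$. Indeed, on a string both
$$
\hat y_{s_{2j-1}}=\frac{(t-j)a+(j-1)b}{t}\qquad\text{and}\qquad
\hat y_{s_{2j+1}}=\frac{(t-j-1)a+jb}{t}
$$
are at most $1-y_{s_{2j}}$.

Call a piece *settled* if $y$ is integral at all its terminals. A frame and an admissible $y$ *represent* $x$ if, for every piece $T$, either $x|_T=\hat y|_T$, or $T$ is settled and $x|_T\in R_T(y)$. Let $X$ be the set of points that have a representation.

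For a fixed frame, the pairs $(x,y)$ satisfying these conditions form a compact set. There are finitely many frames, so $X$ is compact.

**Step 2: properties 1 and 2.** For property 2, take no strings, $K_i=N_i$ and $H=\{s:y_s>\frac12\}$.

For property 1, let $x\in X$ be integral, and take a representation. An unsettled piece would give $x$ a fractional coordinate, so all pieces are settled. Hence $y|_{S_i}$ is the indicator vector of an independent set of $K_i$. Moreover, $x\le y$ on $S_i$, and $x$ selects at most one element of each link. Its support is therefore independent in a reduction of $N_i$, for both $i$.

**Step 3: an extremal representation.** Fix $x\in X$. Choose a representation with as many strings as possible. Subject to this, minimize $|H|$ plus the total number of independent sets of $K_1$ and $K_2$. Then:

- $y_s>\frac12$ for all $s\in H$, since an element with $y_s=\frac12$ can be removed from $H$ without changing $\hat y$;
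- every $s\in S_i$ with $y_s=0$ is a loop of $K_i$, since otherwise we could make it one;
- every set tight for $y$ in $K_i$ is a union of connected components of $K_i$, since otherwise we could refine along it.

Let $V$ be the set of terminals at which $y$ is fractional. By the last two observations, an element of $S_i$ with integral $y$-value forms a component of $K_i$ by itself. Thus every component that meets $V$ lies in $V$. No nonempty proper subset of a component is tight.

Let $W_0\subseteq\mathbb R^V$ be defined by the equations $v(C)=0$, one for each tight component $C\subseteq V$ of $K_1$ or $K_2$. Add a sufficiently short $v\in W_0$ to $y$ on $V$, and recompute the interiors of the strings by (2). The result is admissible, and the settled pieces are unaffected. Setting $x=\hat y$ on the unsettled pieces gives a new point of $X$. The change in $x$ is linear and injective in $v$.

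For a settled piece $T$, the polytope $R_T(y)$ is integral: it is the stable set polytope of a path, possibly with some coordinates fixed to zero. If $x|_T$ is not integral, then it is not a vertex, so it can move both ways along a line in $R_T(y)$.

Let $q$ be the number of settled pieces on which $x$ is not integral. The moves just described can be made simultaneously. They give a subspace $W$, as in the definition of flexibility, of dimension $\dim W_0+q$.

**Step 4: counting dimensions.** A tight component $C\subseteq V$ has at least two elements, because $y(C)$ is an integer. If $|C|=2$, then $C$ is a copy of $U_{1,2}$ and $y(C)=1$.

Form a multigraph on $V$ with an edge of type $i$ for each tight two-element component of $K_i$. Each vertex meets at most one edge of each type. The connected components of this multigraph, which we call *threads*, are therefore paths (possibly single vertices) and even cycles (possibly of length two). Let $p$ be the number of threads.

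The equations of the two-element components have a solution space of dimension $p$. On each thread, there are at most two pairs $(s,i)$ such that $s$ meets no edge of type $i$. Each remaining tight component uses at least three such pairs, and no pair is used twice. Thus there are at most $2p/3$ further equations, and
$$\dim W_0\ge p/3.$$

An end of a string has degree at most one in the multigraph. So a thread contains at most two ends of strings, and its loose elements are consecutive.

Suppose that a thread has at least $2t$ loose elements. The $y$-values of adjacent elements sum to $1$. We can therefore choose $2t-1$ consecutive loose elements with values $a,1-a,\dots,1-a,a$, where $a\le\frac12$. Those in odd positions are not in $H$. Declare this sequence a new string, and delete its links of type $i$, which are components, from $K_i$. Equation (2) holds with $b=a$, and $x=\hat y$ on the new string. This gives a representation of $x$ with more strings, a contradiction.

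Consequently, the pieces that meet any one thread contain at most $3(2t-1)$ elements in total. Every unsettled piece meets a thread. The number of fractional coordinates of $x$ is therefore at most
$$6tp+2tq\le18t\,(p/3+q)\le18t\dim W. \qquad ∎$$

## 5. Rounding all colours simultaneously

The constraints in our rounding are quadratic. The following lemma plays the part of the fact that a homogeneous linear system with few equations has a nonzero solution. It is in the spirit of the second-order index conditions of Agrachev and of Arutyunov in optimization.

**Lemma 6.** Let $g_0,\dots,g_m$ be polynomials of degree at most two on a Euclidean space $W$, with $g_j(0)=0$ and homogeneous quadratic parts $Q_j$. Suppose that every convex combination of $Q_0,\dots,Q_m$ is negative definite on some subspace of dimension $m+1$. Then there are arbitrarily short $w\in W$ with $g_j(w)<0$ for all $j$.

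*Proof.* For $\lambda$ in the probability simplex, put $Q_\lambda=\sum_j\lambda_jQ_j$. The $(m+1)$-st smallest eigenvalue of $Q_\lambda$ is negative and depends continuously on $\lambda$. By compactness, there is $\kappa>0$ such that it is always less than $-\kappa$.

Suppose that $\max_j g_j\ge0$ throughout the closed ball of some radius $\eta>0$ about $0$. Consider
$$G(w)=\frac1n\log\sum_{j=0}^m \exp(ng_j(w))+\kappa\|w\|^2.$$
We have $G(0)=\log(m+1)/n$, while $G\ge\kappa\eta^2$ on the boundary of the ball. So for large $n$, the minimum of $G$ on the ball is attained at an interior point $w^*$.

Let $\lambda$ be the probability vector with $\lambda_j$ proportional to $\exp(ng_j(w^*))$. For $v\in W$, write $d_j=\langle\nabla g_j(w^*),v\rangle$. The second derivative of $G$ at $w^*$ in direction $v$ is
$$2Q_\lambda(v)+2\kappa\|v\|^2+n\Big(\sum_j\lambda_jd_j^2-\big(\sum_j\lambda_jd_j\big)^2\Big).$$
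The conditions $d_0=\dots=d_m$ are $m$ homogeneous linear equations in $v$. They have a nonzero solution in the span of the first $m+1$ eigenvectors of $Q_\lambda$. For this $v$ the last term vanishes, and the second derivative is negative. This contradicts the minimality of $G(w^*)$. ∎

Now let $M_1,M_2$ be loopless matroids on $E$. For each colour $c$ in a finite set, let $E_c\subseteq E$, and let $X_c\subseteq[0,1]^{E_c}$ be $D$-flexible. Put $X=\prod_cX_c$, with coordinates $x_{ec}$ for $e\in E_c$. Fix $0<\varepsilon\le1$, and define
$$
u_e(x)=\Big(1-\sum_cx_{ec}\Big)^2+(1+\varepsilon)\sum_cx_{ec}(1-x_{ec}),\qquad
Z(x)=\{e:\text{ no }x_{ec}\text{ equals }1\}.
$$
The sums run over the colours $c$ with $e\in E_c$. Note that $u_e\ge0$ on $X$, and that $u_e(x)=1$ if all coordinates $x_{ec}$ are zero.

**Lemma 7.** Let $\rho\ge0$, and suppose that $u(x^0)\in\rho P(M_1)\cap\rho P(M_2)$ for some $x^0\in X$. Then there is an integral $x\in X$ such that $Z(x)$ is $(\rho+1+4D/\varepsilon)$-sparse in both matroids.

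*Proof.* Put $\sigma=\rho+1$, $\Lambda=4D/\varepsilon$ and $h(x)=\sum_{e,c}x_{ec}(1-x_{ec})$. Choose $\delta>0$ with $\delta|E|h(x^0)\le1$, and set
$$\tilde u_e(x)=u_e(x)+\delta h(x).$$
Since the matroids are loopless, $\tilde u(x^0)\in\sigma P(M_i)$ for both $i$.

**An extremal state.** A *state* consists of a point $x\in X$ and, for each $i$, a reduction of $M_i$ written as a direct sum of nonempty loopless matroids, called *blocks*. We use the same letter for a block and its ground set. Each block is labelled *open* or *closed*, and we require:

- $\tilde u(x)|_K\in\sigma P(K)$ for every open block $K$;
- $Z(x)\cap K$ is $(\sigma+\Lambda)$-sparse in $K$ for every closed block $K$.

The point $x^0$ with open blocks $M_1,M_2$ is a state. Choose a state that lexicographically maximizes the number of blocks, the number of closed blocks and the number of integral coordinates, in that order.

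Keep its blocks and labels. Let $Y$ be the set of points of $X$ that agree with its point on the integral coordinates and satisfy the conditions for the open blocks. The set $Y$ is nonempty and compact. Passing to a point of $Y$ can only shrink $Z$, so every point of $Y$ gives a maximal state. Let $x$ minimize $h$ on $Y$. Every open block $K$ then has the following two properties.

(a) *Every nonempty proper flat $A$ of $K$ satisfies $\tilde u(x)(A)<\sigma r_K(A)$.* Otherwise we could refine $K$ into two open blocks.

(b) *More than $\Lambda$ elements of $K$ have a fractional coordinate.* Suppose not, and let $\emptyset\ne A\subseteq Z(x)\cap K$. An element $e\in A$ with no fractional coordinate has all its coordinates zero, so $\tilde u_e(x)\ge1$. Hence
$$|A|\le\tilde u(x)(A)+\Lambda\le(\sigma+\Lambda)r_K(A),$$
and we could close $K$.

If $x$ is integral, then all blocks are closed by (b), and the lemma follows. Suppose instead that $x$ has $f>0$ fractional coordinates. We will find a point of $Y$ with smaller $h$.

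**An improving move.** Let $K_1,\dots,K_m$ be the open blocks, where possibly $m=0$. Each element lies in at most two of them, so (b) gives $m\Lambda<2f$. Let $W_c$ be the subspace given by the flexibility of $X_c$ at $x$. Put $W=\bigoplus_cW_c$ and $d=\dim W$. Then $d\ge f/D$, so
$$\frac{\varepsilon d}{2}\ge\frac{2f}{\Lambda}>m. \tag{3}$$

For $w\in W$, define
$$g_0(w)=h(x+w)-h(x),\qquad g_j(w)=\tilde u(x+w)(K_j)-\tilde u(x)(K_j)\quad(1\le j\le m).$$
A convex combination of their quadratic parts, with coefficients $\lambda_0,\dots,\lambda_m$, equals $\mathcal A-\mathcal B$, where
$$
\mathcal A(w)=\sum_e\mu_e\Big(\sum_cw_{ec}\Big)^2,\qquad
\mathcal B(w)=(1+\varepsilon)\sum_e\mu_e\sum_cw_{ec}^2+\gamma\|w\|^2.
$$
Here $\mu_e=\sum_{j\ge1:\,e\in K_j}\lambda_j\ge0$ and $\gamma=\lambda_0+\delta\sum_{j\ge1}\lambda_j|K_j|>0$.

The form $\mathcal B$ is positive definite and diagonal, so the spaces $W_c$ are mutually $\mathcal B$-orthogonal. Choose a $\mathcal B$-orthonormal basis of $W$ in which each vector lies in some $W_c$. A vector $w\in W_c$ has at most one nonzero coordinate for each element $e$. Hence $\mathcal A(w)\le\mathcal B(w)/(1+\varepsilon)$ for each basis vector $w$.

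In this basis, the matrix of $\mathcal A$ is positive semidefinite and has trace at most $d/(1+\varepsilon)$. So at most $d/(1+\varepsilon)$ of its eigenvalues are at least $1$. By (3), the number of eigenvalues smaller than $1$ is at least $\varepsilon d/(1+\varepsilon)>m$. Thus $\mathcal A-\mathcal B$ is negative definite on a subspace of dimension $m+1$.

Lemma 6 now gives arbitrarily short $w\in W$ with all $g_j(w)<0$. For sufficiently short such $w$, the point $x+w$ lies in $X$ and agrees with $x$ on its integral coordinates. In each open block $K_j$, the inequalities for nonempty proper flats continue to hold, by (a) and continuity. The inequality for $K_j$ itself holds because $g_j(w)<0$. Since $\tilde u\ge0$ on $X$, it follows that $x+w\in Y$. But $g_0(w)<0$ means $h(x+w)<h(x)$, a contradiction. ∎

## 6. Proof of Theorem 3

Put $\varepsilon=1/t$. Shorten the lists so that all have the same size $\ell\ge(1+8\varepsilon)k$. For each colour $c$, let $E_c=\{e:c\in L(e)\}$. Let $X_c$ be the set given by Lemma 5 for $M_1|E_c$ and $M_2|E_c$.

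Let $\rho\ge0$ be the least real number for which some partial $L$-colouring has an uncoloured set $U$ that is $\rho$-sparse in both matroids. Fix such a colouring, with colour classes $I_c$. We must show that $\rho\le73t^4$. We may assume that $U\ne\emptyset$, so $1\le\rho\le k$.

Put $\alpha=\varepsilon\rho/\ell\le\varepsilon$. By convexity,
$$y^c=(1-\alpha)\mathbf 1_{I_c}+\frac{\alpha}{\rho}\mathbf 1_{U\cap E_c}\ \in\ P(M_1|E_c)\cap P(M_2|E_c).$$
Property 2 of Lemma 5 gives a point $x\in\prod_cX_c$ with
$$
x_{ec}=\begin{cases}
\varepsilon(1-\varepsilon)/\ell,&e\in U,\\
1-(1+\varepsilon)\alpha,&e\in I_c,\\
0,&\text{otherwise.}
\end{cases}
$$

If $e\in U$, its coordinates sum to $s=\varepsilon(1-\varepsilon)$. Hence
$$u_e(x)\le(1-s)^2+(1+\varepsilon)s=1-\varepsilon(1-\varepsilon)^3\le1-\varepsilon+3\varepsilon^2.$$
If $e\notin U$, put $a=(1+\varepsilon)\alpha$. Then
$$u_e(x)=a^2+(1+\varepsilon)a(1-a)\le(1+\varepsilon)a=\frac{(1+\varepsilon)^2\varepsilon\rho}{\ell}\le(\varepsilon-4\varepsilon^2)\frac\rho k.$$
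The last step uses $(1+\varepsilon)^2\le(1-4\varepsilon)(1+8\varepsilon)$, which holds because $\varepsilon\le1/17<2/33$.

For every $A\subseteq E$ and both $i$, we have $|A\cap U|\le\rho\, r_{M_i}(A)$ and $|A|\le k\,r_{M_i}(A)$. Therefore
$$u(x)(A)\le\big((1-\varepsilon+3\varepsilon^2)+(\varepsilon-4\varepsilon^2)\big)\rho\, r_{M_i}(A)=(1-\varepsilon^2)\rho\, r_{M_i}(A).$$

Apply Lemma 7 with $D=18t$. By property 1 of Lemma 5, we obtain common independent sets $J_c\subseteq E_c$ such that $E\setminus\bigcup_cJ_c$ is $\big((1-\varepsilon^2)\rho+1+72t^2\big)$-sparse in both matroids. Give each element of $\bigcup_cJ_c$ one colour $c$ for which it lies in $J_c$. This is a partial $L$-colouring. By the minimality of $\rho$,
$$\rho\le(1-t^{-2})\rho+1+72t^2.$$
Thus $\rho\le t^2+72t^4\le73t^4$. ∎

## 7. Proof of Theorem 2

We will colour the leftover set $U$ with colours reserved in advance. One global reserve need not meet every list in the right proportion. The next lemma lets us use different reserves on different summands of a reduction.

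**Lemma 8.** Let $M$ be a $k$-colourable matroid on $E$. In a finite probability space, let each $e\in E$ have a set of *bad* outcomes of probability less than $k^{-2}$. Then $M$ has a $(k+1)$-colourable reduction $K_1\oplus\dots\oplus K_m$, together with outcomes $\omega_1,\dots,\omega_m$, such that $\omega_j$ is not bad for any element of $K_j$.

*Proof.* We use induction on $|E|$, the empty case being trivial. By averaging, there is an outcome $\omega$ such that the set $B$ of elements for which it is bad satisfies $|B|<|E|/k^2$.

Among the sets $A$ with $B\subseteq A\subseteq E$, choose one that maximizes $\psi(A)=|A|-(k+1)r_M(A)$. Since $r_M(B)\le|B|$ and $r_M(E)\ge|E|/k$,
$$\psi(B)\ge-k|B|>-|E|/k\ge\psi(E).$$
So $A\ne E$.

For $T\subseteq E\setminus A$, the inequality $\psi(A\cup T)\le\psi(A)$ says that $|T|\le(k+1)r_{M/A}(T)$. Hence $M/A$ is $(k+1)$-colourable. Take $M/A$ as one summand, with outcome $\omega$, and apply induction to the $k$-colourable matroid $M|A$. ∎

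Now let $k$ be sufficiently large, and put
$$\ell=\lfloor k+35k^{5/6}\rfloor,\qquad t=\lceil k^{1/6}\rceil,\qquad q=13k^{-1/6}.$$
Let all lists have size $\ell$. Let $Q$ be a random set containing each colour of $\bigcup_eL(e)$ independently with probability $q$.

**Reserves for $M_1$.** Call $Q$ bad for $e$ unless
$$0.99\,q\ell\le|L(e)\cap Q|\le1.01\,q\ell.$$
By Chernoff's bound, $Q$ is bad for $e$ with probability $\exp(-\Omega(k^{5/6}))<k^{-2}$. Lemma 8 gives a $(k+1)$-colourable reduction $M_1'$ of $M_1$, with a set of colours attached to each summand. Write $Q_1(e)$ for the set attached to the summand containing $e$.

**Reserves for $M_2$.** Keep the sets $Q_1(e)$ fixed. Now call $Q$ bad for $e$ unless
$$|L(e)\cap Q|\le1.01\,q\ell\qquad\text{and}\qquad|L(e)\cap Q_1(e)\cap Q|\ge0.98\,q^2\ell.$$
The second random variable is binomial with mean at least $0.99q^2\ell$. So $Q$ is bad for $e$ with probability $\exp(-\Omega(k^{2/3}))<k^{-2}$. Lemma 8 gives a $(k+1)$-colourable reduction $M_2'$ of $M_2$, and sets $Q_2(e)$ that are constant on each of its summands.

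**The colouring.** Define
$$L'(e)=L(e)\setminus\big(Q_1(e)\cup Q_2(e)\big),\qquad L''(e)=L(e)\cap Q_1(e)\cap Q_2(e).$$
For all sufficiently large $k$,
$$|L'(e)|\ge(1-2.02q)\ell=k+(8.74-o(1))k^{5/6}\ge(1+8/t)(k+1)$$
and
$$|L''(e)|\ge0.98\,q^2k\ge165k^{2/3}\ge146t^4.$$
All these estimates depend only on $k$.

Apply Theorem 3 to $(M_1',M_2')$ and $L'$. It gives an $L'$-colouring of $E\setminus U$, where $\chi(M_i'|U)\le73t^4$ for both $i$. By (1), the pair $(M_1'|U,M_2'|U)$ has an $L''$-colouring. Combine the two colourings.

Consider a summand $K$ of $M_i'$, with attached set $Q_K$. Within $K$, a colour in $Q_K$ occurs only on $U$, and a colour outside $Q_K$ occurs only off $U$. Thus each combined colour class meets $K$ in a subset of a class of one of the two colourings, and this subset is independent in $K$.

Every colour class is therefore independent in $M_1'$ and $M_2'$, and hence in $M_1$ and $M_2$. This is an $L$-colouring of $E$. ∎
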